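\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title{A geometric proof of the breakdown of large gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that irrotational gravity water waves over a flat bottom stop being smooth graphs in finite time as soon as their initial velocity is large enough. This holds in every dimension, in particular for three dimensional fluids, and whatever the shape of the data. In the periodic case it suffices that the energy exceeds a dimensional constant times the weight of the fluid times its initial diameter. In the localized case, for every $(\eta_0,\psi_0)$ with $\psi_0\neq0$, the solution with data $(\eta_0,A\psi_0)$ breaks down for all large $A$. The proof treats the Bernoulli equation as a Hamilton--Jacobi inequality. It shows that a global solution would have to emit a vertical jet, and that a smooth graph cannot survive the fall of this jet.

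\medskip
\noindent\textbf{Keywords.} Water waves system, wave breaking, large data, Hamilton--Jacobi equation, Taylor sign, compensated integrability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quasi-linear character of the Burgers equation
\[\partial_tu+u\partial_xu=0\]
shows itself in two ways. For short times its flow map is not uniformly continuous, and for long times its smooth solutions cease to exist. Said \cite{Said} proved that the water waves system has the first property, because its transport term dominates its dispersive term. It is natural to ask if it also has the second one. For the Whitham equation, which has the dispersion of gravity waves, steep data do break \cite{Hur}.

For the gravity water waves system itself, small localized data give global solutions in deep water \cite{Wu11,GMS,IP,AD}, see also \cite{IPT}, and in three dimensions over a flat bottom \cite{Wang}. Much less is known for large data. There are waves that turn over \cite{Turning} and waves that end in a splash \cite{Splash,CS}. They are found by solving the equations backward from the final configuration, so these results do not decide the fate of a given datum. Special collapsing flows are constructed in \cite{LY}.

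Criteria on the initial data, in the manner of Glassey \cite{Glassey}, have been sought through virial identities. Zhou \cite{Zhou} obtained one in a tank, under the additional requirement that the contact points do not move. Sideris \cite{Sideris}, for a drop, and Alazard and Zuily \cite{AZ}, for zero or negative gravity, proved that the diameter or the slope has to grow, which does not bound the lifespan. To our knowledge it was not known, in any dimension, whether size alone forces a gravity wave to break down.

We show that it does when the bottom is flat:
\begin{itemize}
\item the result holds in every dimension, for periodic and for localized waves,
\item no symmetry, sign or steepness condition is imposed, and the initial surface may be flat,
\item no a priori bound is assumed on the slope or on any other norm of the solution.
\end{itemize}

\subsection{Assumptions on the domain}
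Let $d\geq1$ and let $\D$ be either $\R$ or $\T_L=\R/L\mathbb Z$. The fluid has unit density and occupies
\[\Omega_t=\{(x,y)\in\D^d\times\R:\ 0<y<h(t,x)\},\qquad h=b+\eta,\]
where $b>0$ is the depth at rest. The free surface is $\Sigma_t=\{y=h\}$ and the bottom is $\Gamma=\{y=0\}$. In the periodic case $\eta$ has mean zero, so that the mass is $M=bL^d$.

\subsection{The equations}
Let $g>0$. We consider the Zakharov--Craig--Sulem system \cite{Zakharov,CrS}
\begin{equation}\label{WW}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[2pt]
\partial_t\psi=-g\eta-\frac12|\nabla_x\psi|^2+\dfrac{(\nabla_x\eta\cdot\nabla_x\psi+G(\eta)\psi)^2}{2(1+|\nabla_x\eta|^2)}.
\end{cases}
\end{equation}
Here $G(\eta)\psi=\sqrt{1+|\nabla_x\eta|^2}\,\partial_n\tilde\phi|_{\Sigma_t}$, where $n$ is the outer normal and $\tilde\phi$ is the harmonic function in $\Omega_t$ with $\tilde\phi=\psi$ on $\Sigma_t$ and $\partial_y\tilde\phi=0$ on $\Gamma$.

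Fix $s>2+\frac d2$. A \emph{regular solution} on a time interval $I$ is a solution $(\eta,\psi)\in C^0(I;H^s(\D^d)\times H^s(\D^d))$ such that $\inf_xh(t,x)>0$ for each $t\in I$. It is \emph{global} if $I=[0,+\infty)$. For the local Cauchy theory see \cite{Lannes,ABZ14}. Writing $\nabla=\nabla_{x,y}$, regular solutions conserve the energy
\[E=\frac12\int_{\Omega_t}|\nabla\tilde\phi|^2\,dxdy+\frac g2\int_{\D^d}\eta^2\,dx.\]

\subsection{The potential and the pressure}
We set $\phi=\tilde\phi-gbt$ and define the pressure $P$ by the Bernoulli equation
\begin{equation}\label{Bern}
\partial_t\phi+\tfrac12|\nabla\phi|^2+gy+P=0\quad\text{in }\Omega_t.
\end{equation}
By elliptic regularity, $\phi$ and $\nabla\phi$ are $C^1$ in $(t,x,y)$ up to the boundary. When $\D=\R$, the function $\tilde\phi$ and the corresponding derivatives tend to $0$ as $|x|\to\infty$, locally uniformly in time. The system \eqref{WW} says that $\Sigma_t$ moves with the velocity $\nabla\phi$ and that $P=0$ on $\Sigma_t$, see \cite{ABZ13,AZ}.

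\subsection{Breakdown of the water waves system}
For periodic waves we obtain a scale invariant criterion.

\begin{theorem}\label{T1}
For every $d\geq1$ there is a constant $C_d$ with the following property. Let $g,b,L>0$ and let $(\eta_0,\psi_0)\in H^s(\T_L^d)\times H^s(\T_L^d)$, with $\eta_0$ of mean zero and $h_0=b+\eta_0>0$. If
\begin{equation}\label{crit}
E\geq C_d\,gM\big(L+\max h_0\big),
\end{equation}
then \eqref{WW} has no global regular solution with data $(\eta_0,\psi_0)$.
\end{theorem}

For every $\eta_0$ and every non constant $\psi_0$, the datum $(\eta_0,A\psi_0)$ satisfies \eqref{crit} when $A$ is large. On $\R^d$ a wave of small amplitude can have large energy, and we state the result in this second form.

\begin{theorem}\label{T2}
Let $d\geq1$, $g,b>0$ and $(\eta_0,\psi_0)\in H^s(\R^d)\times H^s(\R^d)$, with $\inf(b+\eta_0)>0$ and $\psi_0\neq0$. There is $A_0>0$ such that, for all $A\geq A_0$, the system \eqref{WW} has no global regular solution with data $(\eta_0,A\psi_0)$.
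\end{theorem}

\begin{remark}
Take $d=2$, $\eta_0=0$ and, for instance, $0\neq\hat\psi_0\in C^\infty_0(\R^2\setminus0)$. The solution is global for small $A$ by \cite{Wang}, and it breaks down for large $A$ by Theorem \ref{T2}. In Theorem \ref{T1} a threshold is needed because of the Stokes waves. The periodicity of $\psi$ excludes uniform currents.
\end{remark}

\begin{remark}
The proofs are by contradiction. They give no value for $C_d$ and no bound on the lifespan. They do not tell whether the surface overturns, reaches the bottom, or becomes singular as a graph. See \cite{dP} for a list of quantities one of which must blow up. We do not treat surface tension, infinite depth or curved bottoms.
\end{remark}

\subsection{Strategy of the proof}
\subsubsection{The Burgers equation}
If $u=\partial_x\Phi$ is a smooth solution, we may assume $\partial_t\Phi+\frac12(\partial_x\Phi)^2=0$. Along any path, $\Phi$ then increases by at most the action of the path, with equality along characteristics. To prove breakdown it is enough to find a characteristic that does not minimize the action.

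\subsubsection{The water waves system}
Since $P\geq0$, equation \eqref{Bern} gives the same inequality for paths that stay in the fluid. The domain is unknown, but as long as the surface is a graph any such path can be lowered. We assume that the solution is global and argue in three steps.
\begin{enumerate}
\item For large data gravity is negligible at first. A virial identity then produces a vertical jet, that is, a tall column of fluid on which $\phi$ is at most about $y^2/2t$.
\item The jet falls back and lowers the potential on the bottom to $-g^2t^3/24$, the action of a free flight of duration $t$. We have no control on the shape or the mass of the jet. We use instead that the minimum of $\phi-S_\nu$, where $S_\nu$ is the potential of a uniform free fall, is a concave function of time. This is a consequence of the sign of the Taylor coefficient.
\item The rest of the fluid cannot follow this potential. On $\R^d$ the low value spreads along the bottom under a large mass of almost still water. On the torus it prevents a particle from landing twice, while the slow particles lack the energy to avoid doing so.
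\end{enumerate}

The positivity of the pressure is the classical argument for the Taylor sign \cite{Wu99,Lannes}. It is combined with virial identities in \cite{Zhou,Sideris}, and the identities that we use are relatives of those in \cite{BO,AZ}. An action principle for surface particles is given in \cite{FCF}. Ballistic jets are known from exact solutions \cite{LH} and from formal and numerical studies \cite{WMW}. On the torus we also use an inequality of Serre \cite{Serre}, recalled in Appendix \ref{App}.

\section{Study of the Bernoulli equation}

\subsection{Prerequisites on regular solutions}
We write $\nabla\phi=(u,v)\in\R^d\times\R$, $D_t=\partial_t+\nabla\phi\cdot\nabla$ and $f_\Gamma(x)=f(x,0)$. Space integrals are over $\Omega_t$, or over the indicated part of it. A \emph{particle} is a solution $X(t)=(x(t),y(t))$ of $\dot X=\nabla\phi$. It satisfies $\ddot X=-\nabla P-ge_y$. The flow of particles preserves volume and maps $\Omega_0$ onto $\Omega_t$ and $\Sigma_0$ onto $\Sigma_t$.

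If lengths are measured in a unit $\ell$, velocities in a unit $V$, times in the unit $\ell/V$ and potentials in the unit $\ell V$, a solution becomes a solution with gravity $g\ell/V^2$. We call the choice $\ell=V^2/g$ \emph{rescaling by $V$}. It makes the gravity equal to $1$.

\begin{lemma}\label{Lact}
We have $P\geq0$ in $\Omega_t$, and $\nabla P=-an$ on $\Sigma_t$ with $a\geq0$. For every Lipschitz path $\gamma(t)=(\gamma_x,\gamma_y)\in\overline{\Omega_t}$,
\begin{equation}\label{act}
\frac d{dt}\phi(t,\gamma(t))\leq\frac12|\dot\gamma|^2-g\gamma_y,\qquad\text{while}\qquad D_t\phi=\frac12|\nabla\phi|^2-gy-P.
\end{equation}
In particular, for $\tau>0$,
\begin{equation}\label{HL}
\phi_\Gamma(t+\tau,x)\leq\phi_\Gamma(t,x')+\frac{|x-x'|^2}{2\tau}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{Bern}, $\Delta P=-|\nabla^2\phi|^2\leq0$ and $\partial_yP=-g<0$ on $\Gamma$. Moreover $P=0$ on $\Sigma_t$, and $\liminf_{|x|\to\infty}P\geq0$ if $\D=\R$. A negative infimum would be attained, and this is impossible in the interior and on either boundary. Thus $P\geq0$, which gives the sign of $a$. Next, by \eqref{Bern},
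\[\frac d{dt}\phi(t,\gamma(t))=\frac12|\dot\gamma|^2-g\gamma_y-\frac12|\dot\gamma-\nabla\phi|^2-P.\]
This proves \eqref{act}. A straight path in $\Gamma$ gives \eqref{HL}.
\end{proof}

The next estimates use only that the surface is a graph. Their constants do not depend on its slope.

\begin{lemma}\label{Lcol}
For $f\in C^1(\overline{\Omega_t})$,
\begin{equation}\label{Hardy}
\int\frac{(f-f_\Gamma)^2}{y^2}\leq4\int(\partial_yf)^2.
\end{equation}
On the torus, the function $r\mapsto r^{-1}|\Omega_t\cap\{y\leq r\}|$ is nonincreasing.
\end{lemma}
\begin{proof}
The first claim is Hardy's inequality on each vertical segment. The second holds because $r^{-1}\min(r,h(t,x))$ is nonincreasing in $r$.
\end{proof}

Finally, let $\xi(t,x,y)$ be Lipschitz, vanish on $\Gamma$, and have bounded support in the fluid. Integrating $D_tv=-\partial_yP-g$ against $\xi$ gives the virial identity
\begin{equation}\label{vir}
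\frac d{dt}\int\xi v=\int\big(vD_t\xi+P\partial_y\xi-g\xi\big).
\end{equation}
For $\xi=\chi(x)\min(y,\lambda)$, with $\lambda>0$ and $\chi\geq0$ a cut-off function, it implies
\begin{equation}\label{locP}
\int_0^T\!\!\int_{y<\lambda}\chi P\leq2\sup_{[0,T]}\Big(2E\int\xi^2\Big)^{1/2}+\lambda\|\nabla\chi\|_{L^\infty}ET+g\int_0^T\!\!\int\xi.
\end{equation}

\subsection{The fall of a jet}
In this paragraph $g=1$. The equation $\partial_tS+\frac12(\partial_yS)^2+y=0$ has the solutions
\[S_\nu(t,y)=(\nu-t)y-\frac12\int_0^t(\nu-t')^2dt'\quad(\nu\in\R),\qquad S(t,y)=\frac{y^2}{2t}-\frac{ty}2-\frac{t^3}{24}.\]
They satisfy
\begin{equation}\label{env}
S_\nu=S-\frac t2\Big(\nu-\frac yt-\frac t2\Big)^2,\qquad S_\nu(t,\nu t)=\frac{\nu^2t}2-\frac{\nu t^2}2-\frac{t^3}6.
\end{equation}
Let $X$ be a surface particle and put $q(t)=(\phi-S_\nu)(t,X(t))$. The vector $w=\nabla(\phi-S_\nu)=\dot X-(\nu-t)e_y$ satisfies $\dot w=-\nabla P=an$. Hence
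\begin{equation}\label{q}
\dot q=\tfrac12|w|^2\geq0,\qquad\ddot q=a\,\partial_n(\phi-S_\nu).
\end{equation}

\begin{proposition}\label{Pland}
Consider a regular solution on $[0,4]$ with $g=1$. Let $0<\eps\leq\frac1{40}$, $0<t_0<\nu\leq1$ and $0\leq t_1\leq t_0/2$. Assume that
\begin{enumerate}
\item[(H1)] $\phi\geq S_\mu-\eps t_0$ on $\Sigma_{t_1}$, for all $\mu\in[0,2]$,
\item[(H2)] $\phi\leq S_\nu+\eps t_0$ at some point of $\overline{\Omega_{t_0}}$.
\end{enumerate}
Then there is $t_*\in[\nu,3]$ such that $\inf_x\phi_\Gamma(t_*,x)\leq S_\nu(t_*,0)+12\eps$.
\end{proposition}

\begin{proof}
Let $m(t)$ and $m_\Gamma(t)$ be the infima of the harmonic function $\phi-S_\nu$ over $\overline{\Omega_t}$ and over $\Gamma$. Both are continuous. Let $t_*$ be the first time in $[\nu,4]$ at which $m=m_\Gamma$, with $t_*=4$ if there is none.

Let $t<t_*$. If the infimum $m(t)$ is attained, it is not attained on $\Gamma$. For $t\geq\nu$ this is the definition of $t_*$, and for $t<\nu$ it follows from $\partial_y(\phi-S_\nu)=t-\nu<0$ on $\Gamma$. By the maximum principle it is then attained at a point of $\Sigma_t$, where $\partial_n(\phi-S_\nu)\leq0$. By \eqref{q}, the particle through this point gives a $C^2$ function $q$ with
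\begin{equation}\label{touch}
q\geq m,\qquad q(t)=m(t),\qquad\ddot q(t)\leq0.
\end{equation}
If the infimum is not attained, then $\D=\R$ and $m(t)=\min_{0\leq y\leq b}(-bt-S_\nu(t,y))$. For $t\geq\nu$ this minimum is at $y=0$, which would give $m(t)=m_\Gamma(t)$. So $t<\nu$, the minimum is at $y=b$, and \eqref{touch} holds with $q(t')=-bt'-S_\nu(t',b)$. In both cases $m(t)$ is also the infimum over $\Sigma_t$.

It follows that $m$ is concave on $[t_1,t_*]$. Otherwise $m$ lies somewhere below its chord $l$ over an interval $[t',t'']$. For small $r>0$ the function $m-l+r(t-t')(t''-t)$ then has an interior minimum, where the function $q$ of \eqref{touch} must satisfy $\ddot q\geq2r$, a contradiction.

By (H1) and (H2), $m(t_1)\geq-\eps t_0$ and $m(t_0)\leq\eps t_0$. Concavity gives
\[m(t)\leq4\eps t\quad\text{for }t_0\leq t\leq t_*.\]
It remains to see that $t_*\leq3$. By \eqref{q}, the inequality (H1) holds on $\Sigma_t$ for all $t\geq t_1$. If $2\nu\leq t<t_*$, we use it with $\mu=t/2$. Since $S_{t/2}-S_\nu\geq\frac t2(\frac t2-\nu)^2$ for $y\geq0$, we get
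\[\frac t2\Big(\frac t2-\nu\Big)^2\leq m(t)+\eps t_0\leq5\eps t.\]
Thus $t\leq2\nu+1\leq3$. Therefore $t_*\leq3$ and $m_\Gamma(t_*)=m(t_*)\leq12\eps$.
\end{proof}

\section{Breakdown of periodic gravity water waves}

\subsection{Reducing the problem to a small cell}
Suppose that Theorem \ref{T1} is false. After rescaling by $\sqrt{E/M}$ we have a sequence of global regular solutions with
\[g=1,\qquad E=M,\qquad\delta:=L+\max h_0\to0.\]
We omit the index of the sequence. Limits and $o(\cdot)$ refer to it, and inequalities are understood for large index. Constants $C$ depend only on $d$. We write $\av f=M^{-1}\int f$. The normalized volume is a probability measure on the set of particles, and $\av\cdot$ also denotes the expectation for this measure.

The estimates of this paragraph use only $g=1$, $E\leq M$ and $L+\max h_0\leq\delta$. These conditions are preserved by a further rescaling by any $V\geq1$. By conservation of energy and by Lemma \ref{LP},
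\begin{equation}\label{basic}
\av{|\nabla\phi|^2}\leq2,\qquad\av{y^2}^{1/2}\leq\delta+\sqrt2\,t,\qquad\int_0^2\av P\,dt\leq C\delta^{\frac1{d+1}}.
\end{equation}
We measure the distance to a vertical ballistic motion by
\[\omega=v-\frac yt,\qquad\mathcal E(t)=\frac12\av{|u|^2+\omega^2}.\]
The quantity $\av{\frac12|\nabla\phi|^2+y}$ is constant, and $\frac d{dt}\av{yv}=\av{v^2+P-y}$ by \eqref{vir}. Expanding the square in $\mathcal E$ we find
\begin{equation}\label{mono}
\mathcal E'=-\frac1t\av{\omega^2+P}-\av\omega\leq-\frac{\av{\omega^2}}{2t}+\frac t2.
\end{equation}

\subsection{Key Lemma and proof of Theorem \ref{T1}}

\begin{lemma}\label{Key1}
After adding a constant to each potential and rescaling each solution by a suitable $V\geq1$, the following holds.
\begin{enumerate}
\item There are times $t_0\to0$ such that $\mathcal E(t_0)\to0$.
\item $\phi_\Gamma(t,x)\to-t^3/24$, uniformly in $x$ and locally uniformly in $t\in(0,2)$.
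\end{enumerate}
\end{lemma}

We first derive a contradiction from the Lemma. Put $\theta=\phi-S$ and $\sigma=\partial_y\theta=\omega+t/2$. By \eqref{act},
\begin{equation}\label{theta}
D_t\theta=\tfrac12|u|^2+\tfrac12\sigma^2-P,
\end{equation}
and point 2 says that $\theta_\Gamma\to0$. By \eqref{mono} and point 1, for each fixed $t>0$,
\begin{equation}\label{sigma}
\int_{t_0}^t\av{\sigma^2}\frac{dt'}{t'}\leq4\mathcal E(t_0)+\frac54t^2\leq2t^2.
\end{equation}

\emph{Step 1: lowering a particle.} For a particle $X=(x,y)$ set
\[f=\ddot y+1,\qquad p=\int_0^2P(t,X(t))\,dt,\qquad N=\int_0^2\chi yf\,dt,\qquad\text{where }\chi(t)=t(2-t).\]
Let $\zeta$ be Lipschitz on $[0,2]$, with $0\leq\zeta\leq y$ and $\zeta(0)=\zeta(2)=0$. For $0<r\leq1$ the path $(x,y-r\zeta)$ stays in the fluid and has the same endpoints as $X$. Comparing the two by \eqref{act} and integrating by parts,
\begin{equation}\label{lower}
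\int_0^2\zeta f\,dt\geq-\frac pr-\frac r2\int_0^2\dot\zeta^2dt.
\end{equation}
By \eqref{basic}, $\av p\to0$. Taking $\zeta=\chi y$ gives $\av{N_-}\leq\av p/r+Cr$ for every $r$, so $\av{N_-}\to0$. Since $f=-\partial_yP$, we also have $\av N=\int_0^2\chi\av P\,dt\to0$. Hence $\av{p+|N|}\to0$.

\emph{Step 2: choice of a slow particle.} Let $\tau=10^{-4}$. At time $\tau$ we have $\av{y^2}\leq3\tau^2$, so $y(\tau)\leq3\tau$ with probability at least $2/3$. By Lemma \ref{Lcol}, $y(\tau)\leq\tau^2$ with probability at least $2\tau/9$. By Markov's inequality together with \eqref{sigma}, \eqref{basic}, \eqref{Hardy} and Step 1, each of the three bounds
\begin{equation}\label{good}
\int_{t_0}^{6\tau}\frac{\sigma^2}t\,dt\leq1440\,\tau,\qquad\int_0^2\dot y^2dt+\int_{t_0}^2\frac{(\theta-\theta_\Gamma)^2}{y^2}\,dt\leq\frac C\tau,\qquad p+|N|\leq o(1)
\end{equation}
fails with probability at most $\tau/20$. In each solution we can therefore choose a particle that satisfies \eqref{good} and $y(\tau)\leq\tau^2$. Along a subsequence its height converges, uniformly and weakly in $H^1(0,2)$, to a function $Y\geq0$ with $Y(0)=0$ and $Y(\tau)\leq\tau^2$. Along the particle, $\sigma$ converges weakly in $L^2_{loc}(0,2)$ to
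\[\sigma_Y=\dot Y-\frac Yt+\frac t2=t\,\frac d{dt}\Big(\frac Yt+\frac t2\Big).\]

Let $\xi\geq0$ be a test function supported in $\{Y>0\}\cap(0,2)$. After multiplying it by a small constant we have $\xi\leq\chi y$. Apply \eqref{lower} to $\zeta=\xi$ and to $\zeta=\chi y-\xi$, pass to the limit, and then let $r\to0$. As $p$ and $N$ tend to $0$, we obtain $\int\xi f\,dt\to0$. Thus
\[\ddot Y=-1\quad\text{on }\{Y>0\}.\]

\emph{Step 3: the particle lands twice.} If $Y>0$ on $(0,3\tau]$, then $Y=\frac12t(s_0-t)$ there with $s_0>3\tau$, which contradicts $Y(\tau)\leq\tau^2$. So $Y(s_1)=0$ for some $s_1\in(0,3\tau]$. If $Y>0$ on $(s_1,2)$, then $Y=\frac12(t-s_1)(s_0-t)$ there with $s_0\geq2$. In that case $\sigma_Y=s_0s_1/2t\geq s_1/t$ and
\[\int_{s_1}^{2s_1}\frac{\sigma_Y^2}t\,dt\geq\frac38>1440\,\tau,\]
which contradicts \eqref{good}. So $Y(s_2)=0$ for some $s_2\in(s_1,2)$.

\emph{Step 4: the particle cannot land twice.} Fix a small $r>0$. Since $Y\in H^1$, we have $Y(t)^2=O(|t-s_j|)$. By Fatou's lemma, the integrals of $y^{-2}$ over $[s_1,s_1+r]$ and over $[s_2-r,s_2]$ tend to infinity. By the second bound in \eqref{good}, each of these intervals contains a time at which $\theta-\theta_\Gamma=o(1)$, hence $\theta=o(1)$. Integrating \eqref{theta} between these two times,
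\[\frac12\int_{s_1+r}^{s_2-r}\sigma^2dt\leq p+o(1)\to0.\]
Thus $\sigma_Y=0$ on $(s_1,s_2)$, so $Y/t+t/2$ is constant on $[s_1,s_2]$. Its values at the endpoints are $s_1/2$ and $s_2/2$. This contradiction proves Theorem \ref{T1}.

\subsection{Proof of point 1 of Lemma \ref{Key1}}
We work before rescaling, so $E=M$. The statement is preserved by any rescaling with $V\geq1$. Add a constant to $\phi$ so that $\min_x\phi_\Gamma(\delta,x)=0$. By \eqref{HL},
\begin{equation}\label{botup}
\phi_\Gamma(t,x)\leq C\delta\quad\text{for }t\geq2\delta.
\end{equation}
Since $\mathcal E(\delta)\leq C$, the inequality \eqref{mono} gives $\int_\delta^1\av{\omega^2}\frac{dt}t\leq C$. So there is a time $t_0$ with
\begin{equation}\label{t0}
\delta^{\frac1{2d+2}}\leq t_0\leq\delta^{\frac1{4d+4}},\qquad\av{\omega^2}(t_0)\leq\frac C{|\log\delta|}.
\end{equation}
The function $\vartheta=\phi-y^2/2t$ satisfies $\partial_y\vartheta=\omega$ and $D_t\vartheta=\frac12(|u|^2+\omega^2)-y-P$. Hence
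\[\int_\delta^{t_0}\mathcal E\,dt=\av\vartheta(t_0)-\av\vartheta(\delta)+\int_\delta^{t_0}\av{y+P}\,dt.\]
By \eqref{Hardy} and the Cauchy--Schwarz inequality, $\av{|\vartheta-\phi_\Gamma|}\leq2\av{y^2}^{1/2}\av{\omega^2}^{1/2}$. This gives $\av\vartheta(\delta)\geq-C\delta$ and, with \eqref{botup} and \eqref{t0}, $\av\vartheta(t_0)\leq o(t_0)$. The last integral is $o(t_0)$ by \eqref{basic} and \eqref{t0}. Thus $\int_\delta^{t_0}\mathcal E\,dt=o(t_0)$. Since $\mathcal E-t^2/4$ is nonincreasing, $\mathcal E(t_0)\to0$.

\subsection{Proof of point 2 of Lemma \ref{Key1}}
\emph{The jet.} We still work before rescaling. At time $t_0$ we have $\av y\to0$, so $\av{|\nabla\phi|^2}\to2$. Since $\mathcal E(t_0)\to0$,
\[\frac1{3Mt_0^2}\int_{\T_L^d}h^3dx=\frac{\av{y^2}}{t_0^2}\to2.\]
The set $\{h<t_0\}$ contributes at most $1/3$ to the left side. Comparing with \eqref{t0}, we find $x_0$ such that
\[V:=\frac{h(t_0,x_0)}{t_0}\geq1,\qquad\int_0^{Vt_0}\omega(t_0,x_0,y)^2dy=o(V^3t_0).\]
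Integrating $\partial_y\vartheta=\omega$ from the bottom and using \eqref{botup},
\begin{equation}\label{jet}
\phi(t_0,x_0,y)\leq\frac{y^2}{2t_0}+o(V^2t_0)\quad\text{for }0\leq y\leq Vt_0.
\end{equation}

\emph{A lower bound on the surface.} Let $X=(x,y)$ be a surface particle and $z=(y-\delta)_+$. On $[0,\delta]$ the path $(x(t),\min(y(t),\delta-t))$ stays in the fluid, starts at $X(0)$ and ends on $\Gamma$, where $\phi(\delta,\cdot)\geq0$. By \eqref{act},
\[0\leq\phi(0,X(0))+\frac12\int_0^\delta\big(|\dot x|^2+\dot y^2\mathbf 1_{y<\delta}+1\big)dt.\]
Combining this with the equality in \eqref{act} along $X$,
\[\phi(\delta,X(\delta))\geq\int_0^\delta\Big(\frac12\dot z^2-z\Big)dt-C\delta.\]
Now $\frac12\dot z^2-z\geq\frac d{dt}S_\mu(t,z(t))$ and $z(0)=0$. Therefore
\begin{equation}\label{barrier}
\phi\geq S_\mu-C\delta(1+\mu)\quad\text{on }\Sigma_\delta,\text{ for all }\mu\geq0.
\end{equation}

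\emph{Conclusion.} We now rescale by $V$. We write $t_0$ for $t_0/V$ and put $t_1=\delta/V$. By \eqref{barrier}, \eqref{jet} and \eqref{env}, the hypotheses of Proposition \ref{Pland} hold for each fixed $\nu\in(0,1]$, with $\eps\to0$.

Let $\beta(t)=\max_x\phi_\Gamma(t,x)$. By \eqref{HL}, $\beta$ is nonincreasing and
\begin{equation}\label{osc}
\beta(t+\delta)\leq\min_x\phi_\Gamma(t,x)+C\delta.
\end{equation}
For $t_1\leq t\leq4$, (H1) and \eqref{q} give $\phi\geq S_{t/2}-o(1)=-\frac t2h-\frac{t^3}{24}-o(1)$ on $\Sigma_t$. We average this in $x$. The mean of $h$ is $b\to0$, and the mean of $\phi|_{\Sigma_t}-\phi_\Gamma$ is $b\av v\to0$. Hence
\begin{equation}\label{betalow}
\beta(t)\geq-\frac{t^3}{24}-o(1)\quad\text{uniformly on }[t_1,4].
\end{equation}
On the other hand, Proposition \ref{Pland}, \eqref{osc} and \eqref{env} give $t_*\in[\nu,3]$ with
\[\beta(t_*+\delta)\leq-\frac{t_*^3}{24}-\frac{t_*}2\Big(\nu-\frac{t_*}2\Big)^2+o(1).\]
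By \eqref{betalow} this forces $t_*\to2\nu$. So $\limsup\beta(t)\leq-(2\nu)^3/24$ for $t>2\nu$. Letting $\nu$ increase to $t/2$, we get $\beta(t)\to-t^3/24$ for $0<t\leq2$. The convergence is locally uniform because $\beta$ is monotone, and \eqref{osc} gives the same limit for the minimum. This ends the proof of Lemma \ref{Key1}.

\section{Breakdown of localized gravity water waves}

\subsection{Reducing the problem to weak gravity}
Measuring velocities in the unit $A$ replaces the data $(\eta_0,A\psi_0)$ by $(\eta_0,\psi_0)$ and the gravity $g$ by $g/A^2$. If Theorem \ref{T2} is false, we thus have a sequence of global regular solutions with fixed data $(\eta_0,\psi_0)$ and with $g\to0$. Their energies are bounded. Limits refer to this sequence, and the constants $c,C>0$ may depend on the data. We write $\phi_0=\phi(0,\cdot)$ and $\lambda=1+\sup h_0$.

For $\lambda'>\lambda-1$ and $\kappa\geq0$, let $z=(y-\lambda'-\kappa t)_+$ and $Z_{\lambda',\kappa}=\int z^2$. Since $\lambda'>b$, the function $z$ has bounded support in the fluid. It vanishes there at $t=0$, and by \eqref{vir}
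\begin{equation}\label{Z}
\frac12Z_{\lambda',\kappa}'=\int z(v-\kappa),\qquad\frac12Z_{\lambda',\kappa}''=\int_{z>0}\big((v-\kappa)^2+P-gz\big).
\end{equation}
The first identity gives $Z_{\lambda',0}\leq2Et^2$. If $\lambda'\geq\lambda-\frac12$, then $z\leq4(y-\lambda+\frac34)_+^2$, so
\begin{equation}\label{z1}
\int z\leq Ct^2.
\end{equation}
We write $Z=Z_{\lambda,0}$.

\subsection{Key Lemma and proof of Theorem \ref{T2}}

\begin{lemma}\label{Key2}
Along a subsequence the following holds.
\begin{enumerate}
\item There are constants $T,c>0$ such that $\max_{[0,T]}Z\geq c$.
\item There are times $t_0\in[g^{-1/8},g^{-1/4}]$ and points $x_0$ such that $V=h(t_0,x_0)/t_0$ is bounded below by a positive constant and
\[\phi(t_0,x_0,Vt_0)\leq\big(\tfrac12+o(1)\big)V^2t_0.\]
\end{enumerate}
\end{lemma}

To deduce the Theorem, rescale by $V$ and keep the same letters for the rescaled quantities. The time $t_0$ becomes $gt_0/V$, the depth becomes $gb/V^2$, and the energy becomes $EV^{-2}(g/V^2)^{d+1}$. So we now have
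\[g=1,\qquad t_0\to0,\qquad cb\leq h_0\leq Cb,\qquad b+\sup|\phi_0|=o(t_0),\qquad E=o(b).\]
By point 2 and \eqref{env}, Proposition \ref{Pland} applies with $t_1=0$, $\nu=1$ and $\eps\to0$. Since $S_1(t,0)\leq-\frac16$ for $t\geq1$, there are $t_*\in[1,3]$ and $x_1$ with $\phi_\Gamma(t_*,x_1)\leq-\frac16+o(1)$. By \eqref{HL},
\begin{equation}\label{low}
\phi_\Gamma(t_*+1,x)\leq-\tfrac18\quad\text{for }|x-x_1|\leq\tfrac14.
\end{equation}

Let $Q=\{|x-x_1|\leq\frac14,\ y<1\}$. Apply \eqref{locP} to $\xi=\chi(x)\min(y,1)$, where $0\leq\chi\leq1$ is a fixed cut-off centered at $x_1$ and equal to $1$ for $|x-x_1|\leq\frac14$. As $\int\xi^2\leq\int\xi\leq\frac12\int\chi h^2dx\leq C(b^2+E)$, we get
\[\int_0^4\!\!\int_QP\leq C(b^2+E)=o(b).\]
The particles that start above $\{|x-x_1|\leq\frac18\}$ have volume at least $cb$. Moreover
\[\int_{\Omega_0}\sup_{[0,4]}|X(t)-X(0)|^2\leq CE=o(b).\]
So, apart from a volume $o(b)$, these particles remain in $Q$ and satisfy $\int_0^4(y+P)dt\leq\frac1{32}$. By \eqref{act} and \eqref{low} they have $\phi-\phi_\Gamma\geq\frac1{16}$ at time $t_*+1$. Hardy's inequality \eqref{Hardy} then gives $cb\leq E=o(b)$. This contradiction proves Theorem \ref{T2}.

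\subsection{Proof of point 1 of Lemma \ref{Key2}}
If the statement fails, then $Z\to0$ locally uniformly on $[0,+\infty)$. Fix a large $T$. The constants below do not depend on $T$, and the estimates hold on $[0,T]$ once $g$ is small enough depending on $T$. Integrating \eqref{Z} twice on $[0,T+1]$ and using \eqref{z1},
\begin{equation}\label{Pup}
\int_0^T\!\!\int_{y>\lambda}P\to0.
\end{equation}
For each $\mu>0$, using \eqref{Hardy} where $y\leq\lambda+1$ and $Z\to0$ elsewhere,
\begin{equation}\label{vol}
\int_{\phi-\phi_\Gamma>\mu}(1+y^2)\leq C_\mu.
\end{equation}

\emph{First case: $\sup\phi_0>0$.} Fix $\mu>0$ with $2\mu<\sup\phi_0$. Let $F$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\mu]$ and to $1$ on $[2\mu,+\infty)$. Let $\mathcal F$ be its primitive vanishing at $0$. These functions will be evaluated at $\phi$. By \eqref{HL}, $\phi_\Gamma(t,\cdot)\leq\phi_\Gamma(0,\cdot)$, which is bounded, and less than $\mu/2$ outside a fixed ball. So \eqref{vol} and $Z\to0$, followed by \eqref{Hardy} and the Cauchy--Schwarz inequality, give
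\begin{equation}\label{Fb}
\int_{\phi>\mu}(1+y^2)\leq C,\qquad\int\mathcal F\leq\int_{\phi>\mu}\big(C+|\phi-\phi_\Gamma|\big)\leq C.
\end{equation}
Put $e=\frac12|\nabla\phi|^2$ and $k=\min(y,\lambda)$. We have the three identities
\begin{align}
\frac d{dt}\int Fe&=\int F'e\,(e+P-gy)-g\int Fv,\label{IA}\\
\frac d{dt}\int Fkv&=\int_{y<\lambda}F(v^2+P)+\int F'kv\,(e-gy)-g\int Fk,\label{IB}\\
\frac d{dt}\int\mathcal F&=\int F(e-gy-P).\label{IC}
\end{align}
Indeed \eqref{IC} follows from \eqref{act}, and \eqref{IB} is \eqref{vir} with $\xi=Fk$. For \eqref{IA} we also use $D_te=-\nabla\phi\cdot\nabla P-gv$ and $-\int F\nabla\phi\cdot\nabla P=2\int F'eP$.

By \eqref{Fb} and $P\geq0$, the right side of \eqref{IA} is at least $\frac12\int F'e^2-o(1)$. As $\phi_0$ is harmonic and not constant, $\int Fe>0$ at $t=0$. Hence
\[\int Fe\geq c,\qquad\int_0^T\!\!\int F'e^2\leq C.\]
The second bound and the bound on the energy give $\int_0^T\!\int F'e^{3/2}\leq C\sqrt T$. By \eqref{IB}, \eqref{Fb} and \eqref{Pup}, it follows that $\int_0^T\!\int FP\leq C\sqrt T$. Then \eqref{IC} and \eqref{Fb} give $cT\leq C\sqrt T$, which is false for large $T$.

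\emph{Second case: $\phi_0\leq0$.} Since $\psi_0\neq0$, the strong maximum principle, applied after reflection across $\Gamma$, shows that $\phi_0(0,0)=-2c_0<0$. Averaging the inequalities \eqref{HL} with $x'=x$ and $x'=0$,
\begin{equation}\label{HL2}
\phi_\Gamma(T,x)\leq-c_0+\frac{|x|^2}{4T}.
\end{equation}
Let $R=T^{7/8}$. We apply \eqref{locP} with a cut-off at scale $R$, for which $\int(\xi+\xi^2)\leq CR^d$ because $Z\to0$. With \eqref{Pup} this gives
\[\int_0^T\!\!\int_{|x|\leq R}P\leq C\Big(R^{d/2}+\frac TR\Big)\leq CT^{7d/16}.\]
The particles with $|x(0)|^2\leq c_0T/2$ have volume at least $cT^{d/2}$. Among them we discard in turn
\begin{itemize}
\item those with $\phi_0<-c_0/4$, whose volume is at most $C$,
\item those with $\sup_{[0,T]}|X-X(0)|>R/2$, whose volume is at most $CT^2/R^2=CT^{1/4}$,
\item those with $\int_0^TP\,dt>c_0/4$, whose volume is at most $CT^{7d/16}$.
\end{itemize}
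For large $T$ a volume at least $cT^{d/2}/2$ remains. For these particles, by \eqref{act},
\[\phi(T,X(T))\geq\frac{|x(T)-x(0)|^2}{2T}-\frac{c_0}2-o(1)\geq\frac{|x(T)|^2}{4T}-\frac{3c_0}4-o(1).\]
By \eqref{HL2} they satisfy $\phi-\phi_\Gamma>c_0/5$ at time $T$. This contradicts \eqref{vol} for large $T$.

\subsection{Proof of point 2 of Lemma \ref{Key2}}
Let $T$ be given by point 1, and put $\kappa=1/2T$ and $W=(Z_{\lambda-1/2,\kappa})^{1/2}$. Then $W(0)=0$ and $W^2\geq Z$ on $[0,T]$. By the mean value theorem there is a time $t'\leq T$ at which $W\geq c$ and $W'\geq c$. As long as $W\geq c$, \eqref{Z}, the Cauchy--Schwarz inequality and \eqref{z1} give $W''\geq-Cgt^2$. Hence $W'\geq c/2$ on $[t',g^{-1/4}]$, and
\begin{equation}\label{tall}
\int_{\{h\geq\kappa t\}}h^3dx\geq3W^2\geq ct^2\quad\text{for }g^{-1/8}\leq t\leq g^{-1/4}.
\end{equation}

Now let $z=(y-\lambda)_+$ and $J=(Z/2t)'$. By \eqref{Z}, $|J|\leq C$ and
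\[J'=\frac1t\int_{y>\lambda}\Big(\big(v-\frac zt\big)^2+P-gz\Big).\]
Using \eqref{z1}, we find $t_0\in[g^{-1/8},g^{-1/4}]$ at which $\int_{y>\lambda}(v-z/t_0)^2\leq C/|\log g|$. We also have $\int v^2\leq C$. Comparing with \eqref{tall}, there is $x_0$ such that $V=h(t_0,x_0)/t_0\geq\kappa$ and, on the vertical segment above $x_0$,
\[\int_0^\lambda v^2dy+|\log g|\int_\lambda^{Vt_0}\Big(v-\frac z{t_0}\Big)^2dy\leq CV^3t_0.\]
We integrate $v=\partial_y\phi$ along this segment. Since $\phi_\Gamma\leq C$,
\[\phi(t_0,x_0,Vt_0)\leq\frac{V^2t_0}2+C+C\sqrt{V^3t_0}+\frac{CV^2t_0}{\sqrt{|\log g|}}.\]
As $V\geq\kappa$ and $t_0\to\infty$, the last three terms are $o(V^2t_0)$. This ends the proof of Lemma \ref{Key2}.

\appendix
\section{Compensated integrability and the pressure of a thin fluid}\label{App}

We use the following case of \cite[Theorem 2.3]{Serre}.

\begin{theorem}[Serre]\label{TS}
Let $N\geq2$ and let $\mathcal A$ be a bounded, compactly supported field of symmetric positive semi-definite $N\times N$ matrices on $\R^N$. If its row-wise divergence is a finite measure, of total mass $\|\operatorname{Div}\mathcal A\|$, then
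\[\int_{\R^N}(\det\mathcal A)^{\frac1{N-1}}\leq C_N\|\operatorname{Div}\mathcal A\|^{\frac N{N-1}}.\]
\end{theorem}

We apply it to the mass-momentum tensor, as is done for gases in \cite{Serre}.

\begin{lemma}\label{LP}
Consider a periodic regular solution on $[0,2]$ with $g=1$, $E\leq M$ and $L+\max h_0\leq1$. Then $\int_0^2\av P\,dt\leq Cb^{\frac1{d+1}}$, with $C$ depending only on $d$.
\end{lemma}

\begin{proof}
On $[0,2]$ we have $\av{|\nabla\phi|^2+y^2}\leq C$. The identity \eqref{vir} with $\xi=y$, and the balance of vertical momentum $\frac d{dt}\int v=\int_{\T_L^d}P_\Gamma\,dx-M$, give
\begin{equation}\label{crude}
\int_0^2\av P\,dt\leq C,\qquad\int_0^2\!\!\int_{\T_L^d}P_\Gamma\,dxdt\leq CM.
\end{equation}
View the solution as a periodic one on $\R^d$. Fix $0\leq\chi\in C_0^\infty(\R^d)$ equal to $1$ on $[0,2]^d$, and define on $\R^{d+2}$
\[\mathcal A=\chi(x)\,\mathbf 1_{\{0<t<2,\ 0<y<h\}}\begin{pmatrix}1&\nabla\phi^\top\\\nabla\phi&\nabla\phi\otimes\nabla\phi+PI_{d+1}\end{pmatrix}.\]
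This matrix is positive semi-definite because $P\geq0$, and its determinant in the fluid is $\chi^{d+2}P^{d+1}$. By the two boundary conditions, the free surface does not contribute to $\operatorname{Div}\mathcal A$. By the Euler equations, what remains consists of the traces of $\chi(1,\nabla\phi)$ at $t=0$ and $t=2$, the weight $\chi e_y$, the force $\chi P_\Gamma e_y$ on the bottom, and the terms in which $\chi$ is differentiated.

By \eqref{crude}, each period cell contributes at most $CM=CbL^d$ to the total mass. The support of $\chi$ meets at most $CL^{-d}$ cells, so $\|\operatorname{Div}\mathcal A\|\leq Cb$. Since $\chi=1$ on at least $L^{-d}$ cells, Theorem \ref{TS} with $N=d+2$ gives
\[b\int_0^2\av P\,dt\leq Cb^{\frac{d+2}{d+1}}.\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABZ13} T. Alazard, N. Burq, C. Zuily, \emph{The water-wave equations: from Zakharov to Euler}, Progr. Nonlinear Differential Equations Appl. 84 (2013).
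\bibitem{ABZ14} T. Alazard, N. Burq, C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014).
\bibitem{AD} T. Alazard, J.-M. Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{AZ} T. Alazard, C. Zuily, \emph{Virial theorems and equipartition of energy for water-waves}, arXiv:2304.07872.
\bibitem{BO} T. B. Benjamin, P. J. Olver, \emph{Hamiltonian structure, symmetries and conservation laws for water waves}, J. Fluid Mech. 125 (1982).
\bibitem{Splash} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. 178 (2013).
\bibitem{Turning} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, M. L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).
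\bibitem{CS} D. Coutand, S. Shkoller, \emph{On the finite-time splash and splat singularities for the 3-D free-surface Euler equations}, Comm. Math. Phys. 325 (2014).
\bibitem{CrS} W. Craig, C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{FCF} F. Fedele, C. Chandre, M. Farazmand, \emph{Kinematics of fluid particles on the sea surface: Hamiltonian theory}, arXiv:1509.08526.
\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012).
\bibitem{Glassey} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).
\bibitem{Hur} V. M. Hur, \emph{Wave breaking in the Whitham equation}, Adv. Math. 317 (2017).
\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
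\bibitem{IP} A. Ionescu, F. Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).
\bibitem{Lannes} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).
\bibitem{LH} M. S. Longuet-Higgins, \emph{A class of exact, time-dependent, free-surface flows}, J. Fluid Mech. 55 (1972).
\bibitem{LY} T. Luo, S. Yang, \emph{Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow}, arXiv:2610.23605.
\bibitem{dP} T. de Poyferr\'e, \emph{Blow-up conditions for gravity water-waves}, arXiv:1407.6881.
\bibitem{Said} A. R. Said, \emph{A geometric proof of the quasi-linearity of the water-waves system}, arXiv preprint (2020).
\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), arXiv:1705.00331.
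\bibitem{Sideris} T. C. Sideris, \emph{Spreading of the free boundary of an ideal fluid in a vacuum}, J. Differential Equations 257 (2014).
\bibitem{Wang} X. Wang, \emph{Global solution for the 3D gravity water waves system above a flat bottom}, Adv. Math. 346 (2019).
\bibitem{WMW} A. Wilkinson, M. A. Morgan, M. Wilkinson, \emph{Hyperbolic free-surface jets}, arXiv:2503.02796.
\bibitem{Wu99} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. 12 (1999).
\bibitem{Wu11} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011).
\bibitem{Zakharov} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).
\bibitem{Zhou} Y. Zhou, \emph{Formulation of finite-time singularity for free-surface Euler equations}, arXiv:1211.4299.
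\end{thebibliography}

\end{document}
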